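# The optimal arithmetic condition for $C^{1+\alpha}$ rigidity of critical circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rotation numbers for which any two smooth critical circle maps of the same odd criticality are $C^{1+\alpha}$ conjugate for some $\alpha>0$. They are exactly those whose continued fraction denominators grow at most exponentially. In finite smoothness the best exponent is comparable to the reciprocal of the growth rate, so it is not universal, even among numbers of bounded type. We also construct real-analytic critical circle maps with the same Diophantine rotation number that are not $C^{1+\alpha}$ conjugate for any $\alpha>0$.

## 1. Introduction

Fix an odd integer $d\ge3$. A *$C^r$ critical circle map*, $r\in\{3,4,\dots,\infty\}$, is an orientation-preserving $C^r$ homeomorphism $f$ of $\mathbb R/\mathbb Z$ with $f'>0$ off $0$ and $f=f(0)+\phi^d$ near $0$. Here $\phi$ is a $C^r$ local diffeomorphism fixing $0$. We use the same letter for a map and its lift.

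Let $\rho=[a_1,a_2,\dots]\in(0,1)$ be irrational, with convergents $p_n/q_n$, and put
$$\beta(\rho)=\limsup_{n\to\infty}\tfrac1n\log q_n\ \ge\ \log\tfrac{1+\sqrt5}{2}.$$
By Yoccoz [Y], two critical circle maps $f,g$ with rotation number $\rho$ satisfy $hf=gh$ for a unique orientation-preserving homeomorphism $h$ with $h(0)=0$. We call $h$ *the* conjugacy, since no other one can be a diffeomorphism. We say that $\rho$ is *rigid in class $C^r$* if, for every pair of $C^r$ maps with rotation number $\rho$, the conjugacy is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$.

### Known results

The following theorem builds on work of de Faria–de Melo [FM1, FM2], Khmelev–Yampolsky [KY], Khanin–Teplinsky [KT] and Guarino–de Melo [GM].

**Theorem 0** (Guarino–Martens–de Melo [GMM, Theorem A]). *For $C^4$ maps with any irrational rotation number, $h$ is a $C^1$ diffeomorphism. Moreover $h(x)=h'(0)x+O(|x|^{1+\alpha_0})$, where $\alpha_0\in(0,1)$ depends only on $d$.*

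The best known sufficient condition for rigidity [FM1, GMM] requires all of the following:

1. $\limsup\frac1n\sum_{j\le n}\log a_j<\infty$;
2. $\frac1n\log a_n\to0$;
3. $\frac1n\sum_{j=k+1}^{k+n}\log a_j\le\omega(n/k)$ for $0<n\le k$, where $t\omega(t)\to0$ as $t\to0$.

In the other direction, de Faria and de Melo [FM1] constructed $C^\infty$ counterexamples when $\limsup\frac1n\log a_n=\infty$ and all $a_n\ge2$. Avila [A] showed that analytic counterexamples exist for some rotation numbers. See [FG] for a survey. To our knowledge, the gap between the two arithmetic conditions has remained open, and no analytic counterexample with Diophantine rotation number was known.

### New results

**Theorem 1.** *Let $4\le r\le\infty$. Then $\rho$ is rigid in class $C^r$ if and only if $\beta(\rho)<\infty$.*

Since $\prod_{j\le n} a_j\le q_n\le 2^n\prod_{j\le n} a_j$, this says that condition 1 alone is necessary and sufficient. For example, $e-2=[1,2,1,1,4,1,1,6,\dots]$ is not rigid. The number with $a_n=2^n$ when $n$ is a power of $2$, and $a_n=1$ otherwise, is rigid. Neither case is covered by the earlier conditions.

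Theorem 1 follows from the next two theorems. A constant is *universal* if it depends only on $d$.

**Theorem 2.** *There are universal $\theta\in(0,1)$ and $b,c>0$ such that, for any two $C^4$ maps with rotation number $\rho$,*
$$|\log h'(x)-\log h'(y)|\le C_{f,g}\big(\theta^n+q_n^{\,b}\,|x-y|\big)\qquad\text{for all }x,y,n.$$
*If $\beta(\rho)<\infty$, then $h$ is $C^{1+\alpha}$ with $\alpha=c/\beta(\rho)$.*

Let $\mathcal D^r$ be the space of orientation-preserving $C^r$ circle diffeomorphisms fixing $0$. Let $\mathcal D^{\rm ent}$ consist of those whose lift is entire, with the topology of locally uniform convergence on $\mathbb C$. These are Baire spaces. Given $f$ with rotation number $\rho$, put
$$g_\Phi=f\circ\Phi+s(\Phi),$$
where $s(\Phi)$ is the unique constant for which $g_\Phi$ has rotation number $\rho$. Let $h_\Phi$ be the conjugacy from $f$ to $g_\Phi$.

**Theorem 3.** *Let $f$ be a $C^\infty$ critical circle map with rotation number $\rho$.*

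*(a) For $3\le r<\infty$ and generic $\Phi\in\mathcal D^r$, the map $h_\Phi$ is not a $C^{1+\alpha}$ diffeomorphism for any $\alpha\in(0,1]$ with $\alpha>Cr/\beta(\rho)$. Here $C$ is universal.*

*(b) If $\beta(\rho)=\infty$, then for generic $\Phi\in\mathcal D^\infty$ it is not $C^{1+\alpha}$ for any $\alpha>0$.*

Thus for fixed finite $r\ge4$ the best exponent is comparable to $1/\beta(\rho)$. The rigidity theorem for $C^3$ maps of bounded type is stated in [GM] "for some universal $\alpha>0$". Taking $\rho=[N,N,\dots]$ shows that this exponent cannot be independent of the bound on the partial quotients.

**Theorem 4.** *There is a universal $\Lambda>1$ with the following property. Suppose that $\log a_n\ge\Lambda^n$ for infinitely many $n$, and that $f$ is real-analytic. Then for generic $\Phi\in\mathcal D^{\rm ent}$, the map $h_\Phi$ is not $C^{1+\alpha}$ for any $\alpha>0$.*

The hypothesis holds for the Diophantine number defined by $a_1=2$ and $a_{n+1}=q_n^{\,m}$, for any integer $m\ge\Lambda$. We do not know whether Theorem 1 holds in full in the analytic class.

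### Method

The starting point is an idea of Goncharuk, Khanin and Kudryashov [GKK], who used it to exclude $C^{2-\nu}$ conjugacies between maps with breaks. They test the conjugacy on the *shortest* interval of a dynamical tower, against distortion accumulated along the *whole* tower.

For a critical map, the base of the $n$-th tower is only exponentially small in $n$, whatever $\rho$ is. Its shortest floor has length at most $1/q_{n+1}$. This gives Theorem 3, through a variant of the surgery in [FM1].

The cross-ratio cocycle of [GKK] is the main tool for Theorem 2. It yields a short estimate for near-parabolic passages, which were analysed by other means in [KT]. Theorem 4 also uses an infinitesimal version of the Lipschitz estimate of [GMM], which we prove below.

## 2. Geometry of dynamical partitions

Put $F_n=f^{q_n}-p_n$ and $c_n=F_n(0)$, and let $I_n$ be the closed interval between $0$ and $c_n$. The maps $F_n$ commute, and $F_{n+1}=F_n^{a_{n+1}}F_{n-1}$. The $n$-th dynamical partition is
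$$\mathcal P_n=\{f^iI_n:0\le i<q_{n+1}\}\cup\{f^iI_{n+1}:0\le i<q_n\}.$$
Let $T_n$ be the closure of $I_{n-1}\setminus I_{n+1}$. When $n$ is fixed, we write
$$a=a_{n+1},\qquad F=F_n,\qquad J_j=F^jF_{n-1}(I_n),\qquad m_j=1+\min(j,a-j)\quad(0\le j\le a).$$
The intervals $J_0,\dots,J_{a-1}$ are consecutive atoms of $\mathcal P_n$ tiling $T_n$, and $J_a\subset I_n\cup I_{n+1}$. *Scale $n$* means the coordinate $x/|I_n|$.

In this section, implied constants depend only on $d$ and on the number of derivatives involved. The estimates hold for all $n$ beyond a threshold that may also depend on $f$.

We use the real bounds of Herman and Świątek, and Yoccoz's lemma on almost parabolic maps, in their eventually universal form [FM1, §3, §4 and Appendices A, B]:

* **(R1)** Adjacent atoms of $\mathcal P_n$ have length ratio at most a universal $K>1$.
* **(R2)** The maps $f^{i}|_{f(I_n)}$, $0\le i<q_{n+1}$, have universally bounded distortion.
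* **(R3)** $|J_j|\asymp|I_n|/m_j^2$ for $0\le j<a$.

It follows that $|T_n|\asymp|I_n|\asymp|I_{n+1}|$, and that an atom $\Delta$ not containing $0$ satisfies $|\Delta|\lesssim\operatorname{dist}(\Delta,0)$.

Every atom is subdivided within two steps. Hence, for a universal $\lambda<1$ and large $m$, an atom of $\mathcal P_n$ inside $\Delta\in\mathcal P_m$ has length $\lesssim\lambda^{n-m}|\Delta|$. For a universal $b$ we also have
$$|I_n|\ge c_fK^{-n},\qquad c_f\,q_{n+1}^{-b}\le|\Delta|\le C_f\lambda^n\quad(\Delta\in\mathcal P_n).\tag{1}$$
To see the lower bound on $|\Delta|$, note that $\mathcal P_n$ cuts $f^iI_{n-1}$ into the intervals $f^iJ_j$ and $f^iI_{n+1}$. By (R2), (R3) and the power law at $0$, each piece has relative length $\gtrsim a_{n+1}^{-2}$. Now use $\prod_{j\le n+1}a_j\le q_{n+1}$ and $q_{n+1}\ge2^{n/2}$.

**Lemma 1.** *Let $f$ be $C^k$, $3\le k<\infty$. In scale $n$, the map $F_n|_{I_{n-1}}$ is bounded in $C^k$, and $F_n'(x)\asymp|x|^{d-1}$.*

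*Proof.* Put $\Delta_i=f^iI_{n-1}$, and $\vartheta_i=|\Delta_i|/\operatorname{dist}(\Delta_i,0)$ for $0<i<q_n$. Fix a large $m_0$. For $m_0\le m<n$, the atoms $\Delta_i\subset T_m$ contribute $O(\lambda^{n-m})$ to $\sum\vartheta_i^2$. The remaining atoms contribute $O_f(\lambda^n)$. Thus $\sum\vartheta_i^2\lesssim1$.

Near $0$ the Schwarzian derivative is $Sf=-\frac{d^2-1}2(\phi'/\phi)^2+S\phi$. So $|D^lSf(x)|\lesssim|x|^{-2-l}$ for small $x$ and $l\le k-3$. Identify each $\Delta_i$ affinely with $[0,1]$, and let $\sigma_i$ be the Schwarzian of $f|_{\Delta_i}$ in this coordinate. We obtain $\sum_i\|\sigma_i\|_{C^{k-3}}\lesssim1$ for large $n$.

Let $\psi_j$ be the map $f^{j-1}:\Delta_1\to\Delta_j$ in these coordinates, for $1\le j\le q_n$. By (R2), $\psi_j'\asymp1$. With $y=(\psi_j')^{-1/2}$ we have
$$S\psi_j=\sum_{0<i<j}(\sigma_i\circ\psi_i)(\psi_i')^2,\qquad y''=-\tfrac12(S\psi_j)\,y.$$
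Hence a $C^{l+1}$ bound for all the $\psi_i$, with $l\le k-3$, gives a $C^{l+3}$ bound for all of them. By induction they are bounded in $C^k$.

Finally, $|\Delta_{q_n}|\asymp|I_n|$, and the affinely normalized map $f:\Delta_0\to\Delta_1$ tends to $x^d$ in $C^k$. ∎

**Lemma 2.** *Let $f$ be $C^k$. In scale $n$, for $0\le j\le a$ and $1\le l\le k$,*
$$DF^j\asymp m_j^{-2},\qquad|D^lF^j|\lesssim m_j^{-2}\qquad\text{on }J_0.$$
*Also $|F(x)-x|\asymp m_j^{-2}$ for $x\in J_j$, $j<a$.*

*Proof.* On $T_n$, the function $\log F'$ is bounded in $C^{k-1}$. The formula $\log DF^j=\sum_{i<j}\log F'\circ F^i$ and the bound $\sum|J_i|\lesssim1$ give bounded distortion. With (R3) this proves the first estimate. Differentiating the same formula and using $\sum m_i^{-2}\lesssim1$ proves the second, by induction on $l$.

For the last estimate, $x$ cuts $J_j$ into two pieces. The interval from $x$ to $F(x)$ consists of one piece and the image of the other, and $F'\asymp1$. ∎

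**Lemma 3.** *Put $z_n=F_n(c_{n+3})$. There is a universal $\delta>0$ such that the closed interval $U_n$ with centre $z_n$ and radius $\delta|I_n|$ has the following properties.*

* *$U_n$ and $F_{n+1}U_n$ are disjoint subsets of $I_n$, at distance $\gtrsim|I_n|$ from its endpoints.*
* *The intervals $f^iU_n$, $0\le i<2q_{n+1}$, are pairwise disjoint and avoid $0$.*

*Proof.* The interval $F_n(I_{n+1})$ is the first fundamental interval of $F_{n+1}$ in $T_{n+1}\subset I_n$. By Lemma 1, $z_n$ cuts it into two pieces of length $\asymp|I_n|$.

The point $F_{n+1}z_n$ lies in $T_{n+1}$ if $a_{n+2}\ge2$. If $a_{n+2}=1$, it equals $F_{n+2}(c_{n+3})\in T_{n+3}$. In both cases it lies in $I_n$, at distance $\gtrsim|I_n|$ from $0$. Since $F_{n+1}'$ is bounded on $I_n$, the first assertion holds for small $\delta$.

The second follows because the interiors of $f^iI_n$, $0\le i<q_{n+1}$, are disjoint and avoid $0$. ∎

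## 3. Proof of Theorem 2

In this section implied constants may depend on $f$ and $g$, but all exponents are universal. By Theorem 0, the function $u=\log h'$ is continuous.

Following [GKK], for a diffeomorphism $\varphi$ on an interval $J$ with endpoints $x,y$, put
$$\xi_\varphi(J)=\xi_\varphi(x,y)=\log\varphi'(x)+\log\varphi'(y)-2\log\frac{\varphi(y)-\varphi(x)}{y-x}.$$
Then $\xi_{\varphi\circ\psi}(J)=\xi_\varphi(\psi J)+\xi_\psi(J)$. The mean value theorem gives $|\xi_\varphi(J)|\le2\operatorname{osc}_J\log\varphi'$. If $\varphi$ is bounded in $C^3$ and $\varphi'\asymp1$, Taylor's formula gives $|\xi_\varphi(J)|\lesssim|J|^2$.

### Step 1. The near-parabolic passage

We claim that, uniformly in $n$,
$$|u(Fx)-u(x)|\lesssim m_j^{-3/2}\qquad(x\in J_j,\ 0\le j<a).\tag{2}$$
We may assume $a\ge3$. Work in scale $n$. Take $x_0\in J_0$, and put $x_j=F^jx_0$ and $y_j=(DF^j(x_0))^{-1/2}\asymp m_j$. Define
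$$A_j=|x_{j+1}-x_j|\,y_jy_{j+1},\qquad B_j=|x_{j+1}-x_{j-1}|\,y_{j-1}y_{j+1}.$$
Both are $\asymp1$ by Lemma 2. Directly from the definitions,
$$A_{j-1}y_{j+1}+A_jy_{j-1}=B_jy_j,$$
$$\frac{A_j}{A_{j-1}}=e^{-\xi_F(x_{j-1},x_j)/2},\qquad \frac{B_{j+1}}{B_j}=e^{-\xi_F(x_{j-1},x_{j+1})/2}.$$
The first ratio is $1+O(m_j^{-4})$ for $1\le j\le a-1$, and so is the second for $1\le j\le a-2$. Summing from $j$ to the middle index gives $B_j/A_{j-1}=R+O(m_j^{-3})$, with $R$ independent of $j$. Therefore
$$y_{j+1}+y_{j-1}=\big(R+O(m_j^{-3})\big)y_j\qquad(1\le j<a).$$

Define $\tilde y_j$ and $\tilde R$ in the same way for $g$ and the point $h(x_0)$. The Wronskian $W_j=\tilde y_{j+1}y_j-\tilde y_jy_{j+1}$ satisfies
$$W_j-W_{j-1}=(\tilde R-R)y_j\tilde y_j+O(1/m_j).$$
Both $W_0$ and $W_{a-1}$ are $O(1)$, while $\sum y_j\tilde y_j\asymp a^3$. Hence $|\tilde R-R|\lesssim a^{-3}\log a$. Summing from the nearer end now gives
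$$|W_j|\lesssim1+\log m_j+m_j^3a^{-3}\log a\lesssim m_j^{1/2}.$$
Thus
$$\frac{\tilde y_{j+1}}{y_{j+1}}-\frac{\tilde y_j}{y_j}=\frac{W_j}{y_jy_{j+1}}=O(m_j^{-3/2}).$$
By the chain rule, $\tilde y_j/y_j=e^{-(u(x_j)-u(x_0))/2}\asymp1$. This proves (2).

### Step 2. The derivative near the critical point

Put $\varepsilon=|I_n|^{\alpha_0/2}$ and $G=g^{q_n}-p_n$. Given $x\in T_n$, choose an interval $J\subset T_n$ containing $x$, of length $\varepsilon|I_n|$. By Theorem 0, both $|hJ|/|J|$ and $|hFJ|/|FJ|$ equal $h'(0)(1+O(\varepsilon))$. By Lemma 1,
$$F'(x)=\frac{|FJ|}{|J|}(1+O(\varepsilon)),\qquad G'(hx)=\frac{|hFJ|}{|hJ|}(1+O(\varepsilon)).$$
So $u(Fx)-u(x)=\log G'(hx)-\log F'(x)=O(\varepsilon)$. A weighted geometric mean with (2) gives
$$|u(Fx)-u(x)|\lesssim\varepsilon^{1/6}m_j^{-5/4}\qquad(x\in J_j).$$
The sum of these bounds over $j$ is $O(|I_n|^\kappa)$, where $\kappa=\alpha_0/12$.

Let $M_n=\sup_{I_{n-1}\cup I_n}|u-u(0)|$. The $F$-orbit of any point of $T_n$ reaches $J_a\subset I_n\cup I_{n+1}$, so $M_n\le M_{n+1}+O(|I_n|^\kappa)$. Since $M_n\to0$, we get $M_n\lesssim|I_n|^\kappa$. This proves the first of the estimates
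$$|u(x)-u(0)|\lesssim|x|^\kappa,\qquad|u(fx)-u(f0)|\lesssim|x|^\kappa.\tag{3}$$
For the second, use $u(fx)=u(x)+\log\big(g'(hx)/f'(x)\big)$. Both $f'$ and $g'$ have the form $\mathrm{const}\cdot x^{d-1}(1+O(x))$, and $h(x)/x=h'(0)+O(|x|^\kappa)$. So the logarithm is a constant plus $O(|x|^\kappa)$.

### Step 3. Transport along the towers

We claim that for a universal $\theta<1$,
$$|\xi_h(J)|\lesssim\theta^n\qquad\text{whenever }J\subset\Delta\in\mathcal P_n.\tag{4}$$
For $J\subset I_n\cup I_{n+1}$ this follows from (3). Otherwise, follow $\Delta$ to the top of its tower. This gives distinct atoms $\Delta_l=f^l\Delta$, $0\le l<s$, not containing $0$, with $f^s\Delta\subset I_n\cup I_{n+1}$. Then $\xi_h(J)=\xi_h(f^sJ)+\sum_{l<s}E_l$, where
$$E_l=\xi_h(f^lJ)-\xi_h(f^{l+1}J)=\xi_f(f^lJ)-\xi_g(hf^lJ).$$

Put $\delta_l=\operatorname{dist}(\Delta_l,0)\gtrsim|\Delta_l|$. The first expression for $E_l$ and (3) give $|E_l|\lesssim\delta_l^\kappa$. The second gives $|E_l|\lesssim(|\Delta_l|/\delta_l)^2$, after rescaling the domains of $f,g$ by $\delta_l$ and their ranges by $\delta_l^d$. Hence
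$$|E_l|\lesssim(|\Delta_l|/\delta_l)^{3/2}\delta_l^{\kappa/4}\lesssim|\Delta_l|^{\kappa/8}\int_{\Delta_l}|x|^{\kappa/8-1}\,dx.$$
The integrals have bounded sum. By (1), estimate (4) holds with $\theta=\lambda^{\kappa/8}$.

### Step 4. Conclusion

Let $x,y\in\Delta\in\mathcal P_n$ with $|x-y|\le|\Delta|/4$, and let $z$ be the endpoint of $\Delta$ farther from $x$. Since $h$ is bi-Lipschitz, the function $w\mapsto\log\frac{h(z)-h(w)}{z-w}$ has derivative $O(1/|\Delta|)$ between $x$ and $y$. Subtracting $\xi_h(y,z)$ from $\xi_h(x,z)$ and using (4), we get
$$|u(x)-u(y)|\lesssim\theta^n+|x-y|/|\Delta|.$$
This is also true if $|x-y|>|\Delta|/4$, because $u$ is bounded.

Points at distance less than $\min_{\mathcal P_n}|\Delta|$ lie in the same atom or in adjacent atoms. Together with (1), this proves the inequality in Theorem 2.

If $\beta=\beta(\rho)<\infty$, then $q_n\lesssim e^{2\beta n}$. Write $\theta=e^{-\gamma}$ and choose $n$ with $|x-y|\asymp e^{-(\gamma+2b\beta)n}$. Then $u$ is Hölder with exponent $\gamma/(\gamma+2b\beta)\ge c/\beta$. ∎

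## 4. Proof of Theorem 3

Recall that two lifts with the same irrational rotation number must agree somewhere. Hence $s(\Phi)$ is unique, and $|s(\Phi)-s(\Psi)|\le\|f\Phi-f\Psi\|_{C^0}$.

Let $\mathcal E(\alpha,M)$ be the set of $\Phi$ for which $h_\Phi$ is a $C^1$ diffeomorphism and $\log h_\Phi'$ is $\alpha$-Hölder with constant at most $M$. By Arzelà–Ascoli and uniqueness of the conjugacy, this set is closed in each of our spaces. For $\Phi,\Psi\in\mathcal E(\alpha,M)$, the conjugacy $H=h_\Psi h_\Phi^{-1}$ from $g_\Phi$ to $g_\Psi$ satisfies
$$|\log H'(x)-\log H'(y)|\le M'|x-y|^\alpha,\qquad M'=2Me^M.\tag{5}$$

Suppose that $\mathcal E(\alpha,M)$ has nonempty interior in $\mathcal D^r$, with $r$ finite. Choose a $C^\infty$ interior point $\Phi$, and apply Section 2 to $g=g_\Phi$. Write $q=q_{n+1}$ and $U=U_n$.

Fix a smooth function $\chi$ supported in $(-\delta/2,\delta/2)$, with $\chi(0)=0$ and $\chi'(0)=1$. Put
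$$X(x)=|I_n|\,\chi\Big(\frac{x-z_n}{|I_n|}\Big),\tag{6}$$
and let $\varphi=\mathrm{id}+tX$ with $t=|I_n|^r$. Define
$$H=g^i\varphi g^{-i}\ \text{ on }g^iU\quad(1\le i\le q),\qquad H=\mathrm{id}\ \text{ elsewhere}.$$
By Lemma 3, $H$ is a smooth diffeomorphism fixing $0$. It commutes with $g$ except at the two ends of this orbit segment. Precisely, $HgH^{-1}=g\circ\Theta$, where
$$\Theta=\varphi\ \text{ on }U,\qquad\Theta=F_{n+1}\varphi^{-1}F_{n+1}^{-1}\ \text{ on }F_{n+1}U,\qquad\Theta=\mathrm{id}\ \text{ elsewhere}.$$
In particular $g\circ\Theta$ has rotation number $\rho$, so it equals $g_{\Phi\circ\Theta}$.

By Lemmas 1 and 3, in scale $n$ the map $F_{n+1}|_U$ and its inverse are bounded in $C^{r+1}$. Therefore, in the original coordinate,
$$\|\Theta-\mathrm{id}\|_{C^r}\lesssim t|I_n|^{1-r}\to0.$$
So $\Phi\circ\Theta\in\mathcal E(\alpha,M)$ for large $n$, and $H$ satisfies (5).

Now test (5) on the shortest of the disjoint intervals $gU,\dots,g^qU$, say $g^iU$. It has length at most $1/q$. We have $H'=1$ at its endpoints and $H'(g^iz_n)=1+t$. Thus
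$$\log(1+|I_n|^r)\le M'q_{n+1}^{-\alpha}\qquad\text{for all large }n.$$
By (1), this implies $\alpha\beta(\rho)\le r\log K$.

Hence $\mathcal E(\alpha,M)$ is nowhere dense when $\alpha>r\log K/\beta(\rho)$. Taking the union over rational $\alpha$ and integer $M$ proves (a).

A neighbourhood in $\mathcal D^\infty$ contains all smooth elements of some $C^r$ neighbourhood, with $r$ finite. So if $\mathcal E(\alpha,M)$ has interior in $\mathcal D^\infty$, the same argument gives $\beta(\rho)<\infty$. This proves (b), and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 4

We approximate the surgery of Section 4 by a trigonometric polynomial. The difficulty is to control the effect of the error independently of the partial quotients.

For a smooth map $g$ with rotation number $\rho$, put $\nu=\lfloor a_{n+1}/2\rfloor$ and
$$\bar x_n=F_n^\nu F_{n-1}(z_n),\qquad Y_n(g)=\log F_{n+1}'(\bar x_n).$$
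Here $\bar x_n=g^l(z_n)$ with $0<l<q_{n+1}$, so $Y_n$ is finite by Lemma 3. It plays the role of the parabolic obstruction in [A].

Both $\bar x_n$ and $F_{n+1}\bar x_n$ lie in the short interval $J_\nu$. For a diffeomorphism $H$ fixing $0$,
$$Y_n(HgH^{-1})-Y_n(g)=\log H'(F_{n+1}\bar x_n)-\log H'(\bar x_n).\tag{7}$$

### 5.1. A linear estimate

Let $g_\tau$ be a curve of smooth critical circle maps with rotation number $\rho$ and $g_0=g$. Assume that it is differentiable at $\tau=0$ in every $C^k$, with velocity $v$. A dot denotes $\partial_\tau|_{\tau=0}$. Put $v_n=\dot F_n$, and let $\eta_n$ be the $C^3$ norm of the vector field $v_n$ on $I_{n-1}$ in scale $n$.

**Proposition 5.** *There is a universal $L>1$ such that, for large $n$,*
$$\eta_n+|\dot z_n|+|\dot Y_n|\le C_gL^n\|v\|_{C^3}.$$

*Proof.* Work in scale $n$, with universal implied constants, and put $\eta=\max(\eta_{n-1},\eta_n)$. Write $\varphi^*w=(w\circ\varphi)/\varphi'$ for the pullback of a vector field.

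Let $w=v_n/F'$, so that $\|w\|_{C^3(T_n)}\lesssim\eta$. On $J_0$ put $V_i=\sum_{j<i}(F^j)^*w$. The chain rule gives
$$\partial_\tau F^i=DF^i\cdot V_i,\qquad v_{n+1}=(DF^a\circ F_{n-1})\,(v_{n-1}+V_a\circ F_{n-1})\quad\text{on }I_n.\tag{8}$$

*Step 1: $|V_a|\lesssim\eta$ at some point of $J_0$.* This is a form of the order argument of [GMM].

Define a self-map $Q$ of $I_n\cup I_{n+1}$ by $Q=F_{n+1}$ on $I_n$ and $Q=F_{n+1}F_n$ on $I_{n+1}\setminus\{0\}$. It is the first return map, except that it skips the returns to $F_n(I_{n+1})$, which lie away from $0$. So the $Q$-orbit of $0$ accumulates at $0$.

Suppose that $\min_{I_n}|v_{n+1}|>C\eta$ with $C$ large. Then the velocities of both branches of $Q$ have the same strict sign. For a suitable small $\tau$, both perturbed branches therefore exceed the original ones by some $\epsilon>0$.

Let $h$ conjugate $g$ to $g_\tau$. The perturbed branches are increasing on all of $\mathbb R$, so $h(x)\ge x$ implies $h(Qx)\ge Qx+\epsilon$. By induction, $h(Q^i0)\ge Q^i0+\epsilon$ for all $i\ge1$. This contradicts $h(0)=0$. Hence $\min_{I_n}|v_{n+1}|\lesssim\eta$, and (8) gives the claim.

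*Step 2: for some affine vector field $\ell_1$,*
$$\|V_a\|_{C^3}\lesssim\eta,\qquad\|V_\nu-(F^\nu)^*\ell_1\|_{C^3}\lesssim\eta.\tag{9}$$
This is immediate for bounded $a$, so assume that $a$ exceeds a large universal constant.

Let $x_*$ minimize $|F(x)-x|$ on $T_n$. By Lemma 2, it lies in some $J_j$ with $m_j\asymp a$. Thus it is at distance $\gtrsim1$ from the endpoints of $T_n$, and
$$F'(x_*)=1,\qquad|F(x_*)-x_*|\lesssim a^{-2},\qquad|x-x_*|\lesssim1/m_j\quad(x\in J_j).$$
Consequently $|F(x)-x|\gtrsim|x-x_*|^2$ on $T_n$. Taylor's formula at a small fixed distance from $x_*$ now gives $|F''(x_*)|\asymp1$.

Consider the linear map sending an affine field $\ell$ to the first and second derivatives of $F^*\ell-\ell$ at $x_*$. In the basis $1,\ x-x_*$, its matrix is
$$\begin{pmatrix}-F''(x_*)&O(a^{-2})\\O(1)&-F''(x_*)+O(a^{-2})\end{pmatrix}.$$
This matrix has bounded inverse. So we can write
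$$w=(F^*\ell-\ell)+\gamma+\tilde w,$$
where $\ell$ is affine with coefficients $O(\eta)$, $\gamma$ is a constant, and $\tilde w$ vanishes at $x_*$ together with its first two derivatives. Then $|D^l\tilde w|\lesssim\eta m_j^{l-3}$ on $J_j$, for $0\le l\le3$.

Fix $x_0\in J_0$. Below, $O(\cdot)$ refers to the $C^3$ norm on $J_0$. Lemma 2 gives
$$\tilde w\circ F^j=\tilde w(F^jx_0)+O(\eta m_j^{-4}),\qquad|\tilde w(F^jx_0)|\lesssim\eta m_j^{-3}.$$
It also gives $\log F'\circ F^i=\log F'(F^ix_0)+O(m_i^{-2})$. Summing this over $i$ between $j$ and $\nu$ yields
$$\frac1{DF^j}=\mu_j\big(\Omega+O(1/m_j)\big),\qquad\mu_j=\frac1{DF^j(x_0)}\asymp m_j^2,\qquad\Omega=\frac{DF^\nu(x_0)}{DF^\nu}.$$
Here $\Omega\asymp1$, and $\Omega$ is bounded in $C^3$. Multiplying and summing, we obtain for $i\le a$
$$V_i=(F^i)^*\ell+\kappa_i\Omega+O(\eta+|\gamma|a^2),\qquad\kappa_i=\sum_{j<i}\mu_j\big(\gamma+\tilde w(F^jx_0)\big).$$

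Since $(F^a)^*\ell=O(\eta)$, Step 1 implies $|\kappa_a|\lesssim\eta+|\gamma|a^2$. On the other hand, $\kappa_a=\gamma\sum_{j<a}\mu_j+O(\eta\log a)$ and $\sum_{j<a}\mu_j\asymp a^3$. For large $a$ these force $|\gamma|a^2\lesssim\eta$ and $|\kappa_a|\lesssim\eta$.

This proves the first estimate in (9). The second follows because $\Omega$ is the pullback of a constant field by $F^\nu$.

*Step 3: conclusion.* By (8), (9) and Lemmas 1 and 2, we have $\eta_{n+1}\lesssim\max(\eta_{n-1},\eta_n)$. Iterating from a fixed level gives the bound on $\eta_n$.

Put $\eta^*=\max(\eta_{n-1},\dots,\eta_{n+3})$. The points
$$z=z_n=F_nF_{n+3}(0),\qquad z'=F_{n+1}z,\qquad y=F_{n-1}z,\qquad y'=F_{n-1}z'$$
have velocities $O(\eta^*)$. Since $F_{n+1}$ commutes with $F^\nu F_{n-1}$,
$$Y_n=\big[\log DF^\nu(y')-\log DF^\nu(y)\big]+\log\frac{F_{n-1}'(z')F_{n+1}'(z)}{F_{n-1}'(z)}.$$
The last term has velocity $O(\eta^*)$, by Lemmas 1 and 3. By Lemma 2, the motion of $y$ and $y'$ contributes $O(\eta^*)$ to the bracket. Finally, (8) and (9) give
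$$\partial_\tau\log DF^\nu=\frac{(DF^\nu\cdot V_\nu)'}{DF^\nu}=\ell_1'+O(\eta)$$
uniformly on $J_0$. The constant $\ell_1'$ cancels in the bracket. So $|\dot Y_n|\lesssim\eta^*$. ∎

### 5.2. The Baire argument

Let $\mathcal B_M\subset\mathcal D^{\rm ent}$ be the set of $\Phi$ for which $g_\Phi$ satisfies (R1), (R3) and Lemma 1 with $k=5$ at all levels $n\ge M$. We take these with their universal constants and with non-strict inequalities. The sets $\mathcal B_M$ are closed, increase with $M$, and cover $\mathcal D^{\rm ent}$.

Lemmas 2 and 3 and Proposition 5 were deduced from these estimates alone. So on $\mathcal B_M$ they hold beyond a common level. The constant $C_g$ comes from finitely many iterates and is locally bounded on $\mathcal B_M$.

It suffices to show that $\mathcal E(\alpha,M)\cap\mathcal B_M$ has empty interior. Suppose that $\Phi_0$ is an interior point. From now on, constants may depend on $f,\Phi_0,\alpha,M$, but not on $n$.

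For $g=g_\Phi$ with $\Phi$ near $\Phi_0$, let $X$ be the field (6), and define by push-forward
$$Z=\sum_{i=1}^{q_{n+1}}(g^i)_*X,\qquad\zeta=X-(F_{n+1})_*X.$$
By Lemmas 1 and 3, these are smooth fields vanishing near $0$, and
$$Z\circ g-g'Z=g'\zeta,\qquad Z'(\bar x_n)=1,\qquad Z'(F_{n+1}\bar x_n)=0,\qquad\|\zeta\|_{C^4}\le CK^{3n}.\tag{10}$$

Let $\zeta_0$ be the field $\zeta$ for $\Phi_0$, and put $N=\lceil(2LK^3)^n\rceil$. Convolve $\Phi_0'\zeta_0$ with a Jackson kernel and subtract the value at $0$. This gives a real trigonometric polynomial $\psi$ of degree at most $N$ such that
$$\psi(0)=0,\qquad\|\psi-\Phi_0'\zeta_0\|_{C^3}\le C(2L)^{-n},\qquad\|\psi\|_{C^4}\le CK^{3n}.$$
Put
$$\Phi_t=\Phi_0+t\psi,\qquad g_t=g_{\Phi_t},\qquad0\le t\le t_n:=e^{-N^2}.$$
On each fixed horizontal strip, $|\psi|\le e^{O(N)}$. So for large $n$ the whole segment $\{\Phi_t\}$ lies in $\mathcal E(\alpha,M)\cap\mathcal B_M$. Let $Z_t,\zeta_t$ be the fields associated with $g_t$.

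The function $s(t)=s(\Phi_t)$ is Lipschitz. At almost every $t$, the curve $g_t$ is therefore differentiable, with velocity $g_t'\psi/\Phi_t'+s'(t)$ of $C^3$ norm $e^{O(n)}$.

Integrating Proposition 5 shows that $c_n$ and $z_n$ move by at most $t_ne^{O(n)}$ along the segment. The same bound holds for the $C^1$ change of $F_{n+1}$ on the interval $U_n$ of $g_0$, which contains the supports of all the fields $X$. Hence $\|\zeta_t-\zeta_0\|_{C^0}\le t_ne^{O(n)}$. Interpolation with the $C^4$ bound in (10) gives $\|\zeta_t-\zeta_0\|_{C^3}\le t_n^{1/4}e^{O(n)}$. Consequently
$$\|\psi/\Phi_t'-\zeta_t\|_{C^3}\le C(2L)^{-n}\qquad(0\le t\le t_n).\tag{11}$$

Fix a point $t\in(0,t_n)$ at which $s$ is differentiable, and consider the curve
$$\hat g_\tau=H_\tau^{-1}g_{t+\tau}H_\tau,\qquad H_\tau=\mathrm{id}+\tau Z_t.$$
All these maps have rotation number $\rho$. By (10), the velocity at $\tau=0$ is
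$$\hat v=g_t'\,(\psi/\Phi_t'-\zeta_t)+s'(t).$$
This velocity vanishes somewhere, since otherwise $\hat g_\tau$ and $\hat g_0$ would agree nowhere for small $\tau\ne0$. So (11) also bounds $s'(t)$, and $\|\hat v\|_{C^3}\le C(2L)^{-n}$.

By (7), (10) and Proposition 5,
$$\Big|\frac d{dt}Y_n(g_t)+1\Big|=\Big|\partial_\tau Y_n(\hat g_\tau)|_{\tau=0}\Big|\le C2^{-n}.$$
The function $t\mapsto Y_n(g_t)$ is Lipschitz, so $|Y_n(g_{t_n})-Y_n(g_0)|\ge t_n/2$ for large $n$.

On the other hand, (5), (7) and (R3) bound this difference by $M'|J_\nu|^\alpha\le Ca_{n+1}^{-2\alpha}$. Therefore
$$\log a_{n+1}\le CN^2\le C'(2LK^3)^{2n}\qquad\text{for all large }n.$$
With $\Lambda=(3LK^3)^2$, this contradicts the hypothesis of Theorem 4. ∎
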